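# Symmetry breaking for rank one orthogonal groups: all representations, all parameters, all codimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimension of the space of symmetry breaking operators between any two irreducible admissible representations, or any two principal series, of $O(n+1,1)$ and $O(d+1,1)\times O(n-d)$. Open subgroups and spin covers are included. We also compute all higher Ext groups and prove automatic continuity. Finally, we count the differential symmetry breaking operators for arbitrary irreducible bundles and weights, on spheres and on Lie balls. The main tool is the local cohomology of a $\mathfrak g$-module, viewed as a module over the polynomial ring $U(\mathfrak n)$.

## 1. Introduction

Clerc [C] constructs symmetry breaking differential operators on tube domains. His explicit example restricts from the Lie ball $D_n$ to the bidisc $D_2$, for scalar bundles and for the weights supplied by regular Clifford modules. More generally, the unital subalgebras of the rank two Jordan algebra give embeddings $D_d\subset D_n$, governed by the pair
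$$(\mathfrak g,\mathfrak g')=\big(\mathfrak{so}(n+2,\mathbb C),\ \mathfrak{so}(d+2,\mathbb C)\oplus\mathfrak{so}(n-d,\mathbb C)\big).$$
Another real form of this pair acts conformally on spheres $S^d\subset S^n$. It has the same differential operators, and nonlocal ones as well. The basic problem is to determine how many operators there are for arbitrary representations.

### Previous results

Most known results concern $d=n-1$.

- Differential operators are classified for scalars and spinors [J, KØSS, KP] and for differential forms [KKP, FJS].
- Kobayashi and Speh [KS1, KS2] classify all operators for scalars and forms, and for irreducible representations with trivial infinitesimal character. For general principal series they find the multiplicity at generic parameters. They conjecture an extension to the infinitesimal characters of finite-dimensional representations, and announce a criterion in that setting in [KS3].
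- For arbitrary bundles the problem was open even for $n=3$. Pérez-Valdés [PV] settles part of that case and lists the rest as unsolved.
- Kobayashi [K] proves that multiplicities are constant on certain regions of nonsingular parameters. This reduces their computation to one base point in each region.
- Kobayashi's automatic continuity conjecture was verified for spherical principal series by Frahm and Ørsted [FØ].

In higher codimension, Frahm [F] constructs holomorphic families of operators between principal series.

### Notation

Let $n\ge2$, $1\le d\le n-1$ and $c=n-d$. Let $G$ be a Lie group with a homomorphism to $O(n+1,1)$ that has finite kernel and open image. Let $G'$ be an open subgroup of the preimage of $O(d+1,1)\times O(c)$. The pair $(O(n+1,1),O(n,1))$ is an example. Lie algebras are complexified.

Let $K$ be the preimage of $O(n+1)\times O(1)$ and put $K'=K\cap G'$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak s$ and $\mathfrak g'=\mathfrak k'\oplus\mathfrak s'$, and let $\mathfrak s''$ be the orthogonal complement of $\mathfrak s'$ in $\mathfrak s$.

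Choose a real $h\in\mathfrak s'$ such that $\operatorname{ad}h$ has eigenvalues $0,\pm1$. It defines parabolic subgroups $P=MAN$ and $P'=M'AN'$, with Levi factors $L$ and $L'$. Here $\mathfrak n$ is the $(+1)$-eigenspace, which is abelian of dimension $n$. Put $\mathfrak u=\mathfrak n\cap\mathfrak g'$, of dimension $d$.

For an irreducible $M$-module $V$, let $V_\lambda$ be $V$ with $h$ acting by $\lambda\in\mathbb C$. Define $W_\nu$ likewise for an irreducible $M'$-module $W$. The principal series are the Harish-Chandra modules
$$I(V,\lambda)=\operatorname{Ind}_P^GV_\lambda,\qquad J(W,\nu)=\operatorname{Ind}_{P'}^{G'}W_\nu,$$
with unnormalized induction. A superscript $\infty$ denotes the Casselman–Wallach globalization, and $[X:Y]$ is the multiplicity of $Y$ in $X$.

Identify $G/P$ with the unit sphere $\operatorname{Ad}(K)h\subset\mathfrak s$, and let $\Sigma\cong S^{c-1}$ be its intersection with $\mathfrak s''$. Let $\mathcal V(\Sigma)$ be the space of $K'$-finite sections of $\mathcal V=K\times_MV$ over $\Sigma$.

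For a Harish-Chandra module $\Pi$, let $\Pi_{\le t}$ be the sum of the $\mathfrak k$-types whose highest weight $(\mu_1,\mu_2,\dots)$ has $\mu_1\le t$. Sums over $F$ run over the irreducible finite-dimensional representations of $G$.

### Results

**Theorem A.** Let $\Pi$ and $\pi$ be Harish-Chandra modules of $G$ and $G'$.

1. Restriction followed by the Yoneda product gives a map
$$\operatorname{Ext}^i_{\mathfrak g',K'}(\Pi,\pi)\longrightarrow\bigoplus_{F,\,b}\operatorname{Hom}\Big(\operatorname{Ext}^b_{\mathfrak g,K}(F,\Pi),\ \operatorname{Ext}^{b+i}_{\mathfrak g',K'}(F,\pi)\Big)$$
that is bijective for $i\ge1$ and surjective for $i=0$.

2. Suppose each of $\Pi,\pi$ is irreducible or a principal series. Then every $(\mathfrak g',K')$-map $\Pi\to\pi$ extends continuously to $\Pi^\infty\to\pi^\infty$, and
$$\dim\operatorname{Hom}_{G'}(\Pi^\infty,\pi^\infty)=\chi(\Pi,\pi)-\sum_F\sum_{a>b}(-1)^{a-b}\dim\operatorname{Ext}^b_{\mathfrak g,K}(F,\Pi)\,\dim\operatorname{Ext}^a_{\mathfrak g',K'}(F,\pi).$$
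Here, for all sufficiently large integers $t$,
$$\chi(\Pi,\pi)=\sum_i(-1)^i\dim\operatorname{Hom}_{K'}\big(\wedge^i\mathfrak s'\otimes\Pi_{\le t-i},\ \pi\big).\tag{1}$$

3. For a principal series, $\chi(I(V,\lambda),\pi)=\dim\operatorname{Hom}_{K'}(\mathcal V(\Sigma),\pi)$.

The formula involves only the compact types and the relative Lie algebra cohomology of $\Pi$ and of $\pi$ separately. These are classically known [BW, Co]. If $\Pi$ has no cohomology with finite-dimensional coefficients, part 1 shows that $\operatorname{Hom}(\Pi,\cdot)$ is exact on Harish-Chandra modules of $G'$.

For principal series the formula becomes very short. By Kostant's theorem, a simple $\mathfrak l$-module occurs in the $\mathfrak n$-homology of at most one simple finite-dimensional $\mathfrak g$-module, and then in just one degree. So there is at most one $p$ for which
$$\Phi=\bigoplus_F\operatorname{Hom}_L\big(H_p(\mathfrak n,F),V_\lambda\big)\otimes F$$
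is nonzero. If there is none, put $\Phi=0$ and $p=0$. For connected $G$, a nonzero $\Phi$ is irreducible, and $I(V,\lambda)$ sits in position $p$ of its Bernstein–Gelfand–Gelfand (BGG) complex. Put
$$m_a=[H_a(\mathfrak u,\Phi):W_\nu].$$
These numbers are given by finite-dimensional branching and Kostant's theorem.

**Theorem B (all operators).** For all $V,W,\lambda,\nu$,
$$\dim\operatorname{Hom}_{G'}\big(I(V,\lambda)^\infty,J(W,\nu)^\infty\big)=[\mathcal V(\Sigma):W]+m_p+m_{p+1}.$$

For $(O(n+1,1),O(n,1))$ the first term is $\dim\operatorname{Hom}_{O(n-1)}(V,W)$, the generic multiplicity of [KS2].

**Theorem C (differential operators).** For all $V,W,\lambda,\nu$, the differential symmetry breaking operators $I(V,\lambda)^\infty\to J(W,\nu)^\infty$ form a space of dimension
$$[S^{\nu-\lambda}(\mathfrak n/\mathfrak u)\otimes V:W]+m_{p+1}.$$
The first term is zero unless $\nu-\lambda\in\mathbb N=\{0,1,\dots\}$. Taken for the connected spin groups, the same formula counts the continuous symmetry breaking operators $\mathcal O(D_n,V_\lambda)\to\mathcal O(D_d,W_\nu)$.

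To my knowledge these theorems are new beyond the special cases described above. They determine existence and multiplicity; we do not give coordinate formulas for every operator. In Section 9 we deduce the Kobayashi–Speh conjecture, the dimensions left open in [PV], and the classification in Clerc's example.

The strategy of computing an Euler characteristic and then the higher Ext groups is due to Prasad [P] in the $p$-adic setting. The new step is Proposition 2. It shows that the low-degree local cohomology of a module over $U(\mathfrak n)$ is accounted for by its relative Lie algebra cohomology.

## 2. Standard facts

We use the homological algebra of $(\mathfrak g,K)$- and $(\mathfrak g,M)$-modules as in [BW, KV].

**(F1) Casselman and Casselman–Wallach** [W]. Every irreducible Harish-Chandra module is a submodule of a principal series and a quotient of one. The functor $\Pi\mapsto\Pi^\infty$ is exact. Every linear form on $\Pi/\mathfrak n^k\Pi$ extends continuously to $\Pi^\infty$.

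**(F2) Shapiro's lemma.** For a bounded complex $C$ of $(\mathfrak g',K')$-modules,
$$\operatorname{Ext}^i_{\mathfrak g',K'}(C,J(W,\nu))=\operatorname{Ext}^i_{\mathfrak p',M'}(C,W_\nu).$$
Let $H_j(\mathfrak u,C)$ be the cohomology in degree $-j$ of the Koszul complex $\wedge^\bullet\mathfrak u\otimes C$. Write $Y_W=\operatorname{Hom}_{M'}(W,Y)$. The Hochschild–Serre spectral sequence gives exact sequences
$$0\to\operatorname{Ext}^1_{\mathbb C[h]}(H_{i-1}(\mathfrak u,C)_W,\mathbb C_\nu)\to\operatorname{Ext}^i_{\mathfrak g',K'}(C,J(W,\nu))\to\operatorname{Hom}_{\mathbb C[h]}(H_i(\mathfrak u,C)_W,\mathbb C_\nu)\to0.\tag{2}$$
Since $h$ is semisimple on a finite-dimensional $G$-module $F$, it follows that
$$\dim\operatorname{Ext}^a_{\mathfrak g',K'}(F,J(W,\nu))=[H_a(\mathfrak u,F):W_\nu]+[H_{a-1}(\mathfrak u,F):W_\nu].\tag{3}$$
The same statements hold for $G$.

**(F3) Comparison of $K$ and $M$.** The sphere $K/M=S^n$ is simply connected, so finite-dimensional $(\mathfrak g,M)$-modules are $G$-modules. For a bounded complex $C$ of $(\mathfrak g,K)$-modules with cohomology in degrees $\ge0$,
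$$\operatorname{Ext}^b_{\mathfrak g,K}(F,C)=\operatorname{Ext}^b_{\mathfrak g,M}(F,C)\qquad(b\le n-1).\tag{4}$$
Indeed, in the Hochschild–Serre spectral sequence of the subalgebra $\mathfrak k$, row $0$ is the $(\mathfrak g,K)$-complex. Rows $0<j<n$ vanish because $H^j(S^n)=0$.

The compact dual of $G/K$ is $S^{n+1}$. Together with (4), this gives, for finite-dimensional $F_1,F_2$,
$$\operatorname{Ext}^a_{\mathfrak g,K}(F_1,F_2)=0\quad(1\le a\le n),\qquad\operatorname{Ext}^a_{\mathfrak g,M}(F_1,F_2)=0\quad(1\le a\le n-1).\tag{5}$$

**(F4) Good filtrations.** Put $S=U(\mathfrak n)$, a polynomial ring with spectrum $\mathbb C^n$. Let $\Delta\in S$ be the $M$-invariant quadratic element. For a $K$-stable good filtration of a Harish-Chandra module $\Pi$, the module $\operatorname{gr}\Pi$ is finitely generated over
$$S(\mathfrak s)=S(\mathfrak g/\mathfrak k)=S[h].$$
With a suitable normalization, the symbol of the Casimir element is $\Omega=h^2+\Delta$. It acts nilpotently on $\operatorname{gr}\Pi$. Hence $\operatorname{gr}\Pi$ and $\Pi$ are finitely generated over $S$, as in the theorem of Casselman and Osborne.

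## 3. Modules over $U(\mathfrak n)$

For an $S$-module $X$, let $\Gamma X$ be the submodule of vectors killed by a power of $\mathfrak n$. Its derived functors $R^b\Gamma$ are local cohomology at $0\in\mathbb C^n$. If $X$ is a $\mathfrak g$-module, so is $\Gamma X$, because $\operatorname{ad}\mathfrak n$ is nilpotent.

**Lemma 1.** Let $X$ be a $(\mathfrak g,M)$-module that is finitely generated over $S$.

(a) $R^b\Gamma X$ is finite-dimensional for $b\le n-2$.

(b) For $j\ge1$, the $S$-module $H_j(\mathfrak u,X)$ is supported at $0$.

(c) If $X$ is a Harish-Chandra module, it is locally free on $\mathbb C^n\setminus\{0\}$, and (a) also holds for $b=n-1$.

*Proof.* The Lie algebra $\mathfrak l$ acts compatibly on $S$ and on $\operatorname{Ext}^i_S(X,S)$. So the support of $\operatorname{Ext}^i_S(X,S)$ is stable under $\mathbb C^\times\times SO(n,\mathbb C)$. It has codimension at least $i$. It therefore lies in the cone $\{\Delta=0\}$ for $i=1$, and in $\{0\}$ for $i\ge2$.

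By local duality, $R^b\Gamma X$ is the Matlis dual of the stalk of $\operatorname{Ext}^{n-b}_S(X,S)$ at $0$. This proves (a).

For (b), put $R=S/\mathfrak uS$, so that $H_j(\mathfrak u,X)=\operatorname{Tor}^S_j(R,X)$. At every nonzero point, $X$ has projective dimension at most one. At such a point, $\operatorname{Tor}_j$ vanishes for $j\ge2$, and $\operatorname{Tor}_1$ embeds in a free module over the local ring of $R$. But $\operatorname{Tor}_1$ is supported in $\{\Delta=0\}$, and $\Delta$ is nonzero in the domain $R$ because $d<n$. So $\operatorname{Tor}_1$ vanishes there too.

For (c), note that $X$ is locally free off the cone. Its $S$-torsion submodule $X_0$ thus consists of the vectors killed by a power of $\Delta$. Since $\operatorname{ad}\Delta$ is locally nilpotent on $U(\mathfrak g)$, $X_0$ is a Harish-Chandra submodule.

The null cone $\{\Omega=0\}$ has just two $K_{\mathbb C}$-orbits, so the support of $\operatorname{gr}X_0$ has dimension $n$ or is contained in $\{0\}$. By (F4), a good filtration of $X_0$ is also good over $S$. Since $X_0$ is $S$-torsion, dimension $n$ is impossible. Hence $X_0$ is finite-dimensional, and so is supported at $0$.

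Thus $X$ is torsion-free off $0$, and therefore locally free in codimension one. The support of $\operatorname{Ext}^1_S(X,S)$ is then invariant of codimension at least two, so it lies in $\{0\}$. Both assertions follow. ∎

## 4. Removing the cohomology

We treat two cases together.

- **Case I:** $(B,r)=(K,n)$, and $X$ is a Harish-Chandra module.
- **Case II:** $(B,r)=(M,n-1)$, and $X$ is as in Lemma 1.

Put
$$E^b(X)=\bigoplus_F\operatorname{Ext}^b_{\mathfrak g,B}(F,X)\otimes F.$$
In Case I these modules are finite-dimensional, by Wigner's lemma and admissibility. In Case II we assume that they are. The tautological classes in $\operatorname{Ext}^b(E^b(X),X)$ define a distinguished triangle of complexes of $(\mathfrak g,B)$-modules
$$E=\bigoplus_{b=0}^rE^b(X)[-b]\longrightarrow X\longrightarrow C\longrightarrow E[1].\tag{6}$$

**Proposition 2.** We have $R^b\Gamma C=0$ for $b<r$, and $H_j(\mathfrak u,C)=0$ for $j\ge1$. In Case I we also have $\Gamma H_0(\mathfrak u,C)=0$.

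*Proof.* **Step 1: vanishing of Ext.** By (5), for $b\le r$ we have $\operatorname{Ext}^b_{\mathfrak g,B}(F,E)=\operatorname{Hom}_G(F,E^b(X))$. This maps bijectively to $\operatorname{Ext}^b_{\mathfrak g,B}(F,X)$. Hence $\operatorname{Ext}^b_{\mathfrak g,B}(F,C)=0$ for $b<r$.

Since $E^0(X)\to X$ is injective, $C$ has cohomology in degrees $\ge0$. Using (4) in Case I, we obtain in both cases
$$\operatorname{Ext}^b_{\mathfrak g,M}(F,C)=0\qquad(b<r).\tag{7}$$

**Step 2: injective modules.** Let $\mathcal I$ be an injective $(\mathfrak g,M)$-module. It is injective as an $(\mathfrak m+\mathfrak n,M)$-module, since restriction has an exact left adjoint. For every $M$-type $\tau$ and $i>0$,
$$\operatorname{Hom}_M\big(\tau,\operatorname{Ext}^i_S(S/\mathfrak n^kS,\mathcal I)\big)=\operatorname{Ext}^i_{\mathfrak m+\mathfrak n,M}(\tau\otimes S/\mathfrak n^kS,\mathcal I)=0.$$
Taking the direct limit over $k$ gives $R^i\Gamma\mathcal I=0$ for $i>0$.

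Consequently $Q=\mathcal I/\Gamma\mathcal I$ satisfies $R\Gamma Q=0$. Since $R\operatorname{Hom}_S(\mathbb C,Q)=R\operatorname{Hom}_S(\mathbb C,R\Gamma Q)$, we get $H^*(\mathfrak n,Q)=0$.

The Hochschild–Serre spectral sequence of the subalgebra $\mathfrak m+\mathfrak n$ converges to $\operatorname{Ext}^*_{\mathfrak g,M}(F,Q)$ and has first page
$$H^j\Big(\mathfrak n,\operatorname{Hom}\big(\wedge^a(\mathfrak g/(\mathfrak m+\mathfrak n))\otimes F,\ Q\big)\Big)^M.$$
The coefficient module has a finite $\mathfrak n$-stable filtration with quotients $Q$. Therefore $\operatorname{Ext}^*_{\mathfrak g,M}(F,Q)=0$.

**Step 3: vanishing of local cohomology.** Take an injective resolution $C\to\mathcal I^\bullet$ in $(\mathfrak g,M)$-modules. By Step 2, the complex of $(\mathfrak g,M)$-modules $\Gamma\mathcal I^\bullet$ computes $R\Gamma C$, and
$$\operatorname{Ext}^*_{\mathfrak g,M}(F,\Gamma\mathcal I^\bullet)=\operatorname{Ext}^*_{\mathfrak g,M}(F,C).$$
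Suppose $b<r$ is the least degree with $R^b\Gamma C\ne0$. By Lemma 1 and (6), this module is finite-dimensional, so it contains some $F$. Then
$$\operatorname{Ext}^b_{\mathfrak g,M}(F,C)=\operatorname{Hom}_{\mathfrak g,M}(F,R^b\Gamma C)\ne0,$$
contrary to (7).

**Step 4: the Koszul complex.** As a complex of $S$-modules, $D=\wedge^\bullet\mathfrak u\otimes C$ is an iterated extension of copies of $C[j]$ with $0\le j\le d$. Hence $R^i\Gamma D=0$ for $i<r-d$. We have $r-d\ge0$, with strict inequality in Case I.

If $i$ is the least degree with $H^iD\ne0$, then $R^i\Gamma D=\Gamma H^iD$. For $i<0$, Lemma 1(b) and (6) give $\Gamma H^iD=H^iD$, a contradiction. Thus $D$ has no cohomology in negative degrees. In Case I, it follows that $\Gamma H^0D=R^0\Gamma D=0$. ∎

In particular, (6) gives isomorphisms of $(\mathfrak l',M')$-modules
$$H_j(\mathfrak u,X)\cong\bigoplus_bH_{j+b}(\mathfrak u,E^b(X))\qquad(j\ge1).\tag{8}$$
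We may sum over all $b$, since the terms with $b\ge d$ vanish.

## 5. Proof of Theorem A(1)

Apply Case I to $X=\Pi$, and put $Y=H_0(\mathfrak u,C)$. By (6), the map $\Pi/\mathfrak u\Pi\to Y$ has finite-dimensional kernel and cokernel, both supported at $0$.

**Lemma 3.** For every $W$, the $\mathbb C[h]$-modules $(\Pi/\mathfrak u\Pi)_W$ and $Y_W$ are finitely generated, and $Y_W$ is free.

*Proof.* By (F4), $\operatorname{gr}(\Pi/\mathfrak u\Pi)$ is finitely generated over $R[h]$, where $R=S/\mathfrak uS$. Each $M'$-isotypic component is therefore finitely generated over $R^{M'}[h]$. The image of $M'$ in $O(\mathfrak n/\mathfrak u)$ contains $SO(c)$, so this ring is finite over $\mathbb C[h,\Delta]$. Since $h^2+\Delta$ acts nilpotently, finite generation over $\mathbb C[h]$ follows.

By Lemma 1(c), $Y$ is locally free over $R$ away from $0$. Also $\Gamma Y=0$. Hence $\Delta$ is injective on $Y$. It commutes with $M'$, and $[h,\Delta]=2\Delta$.

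If $Y_W$ contained an $h$-eigenvector $y$, the vectors $\Delta^ky$ would be eigenvectors with infinitely many different eigenvalues. This is impossible in a finitely generated $\mathbb C[h]$-module. So $Y_W$ is torsion-free, hence free. ∎

Proposition 2, Lemma 3 and (2) give
$$\operatorname{Ext}^i_{\mathfrak g',K'}(C,J)=0\qquad(i\ge1)$$
for every principal series $J$.

We claim that the same vanishing holds for every Harish-Chandra module $\pi$ in place of $J$. It holds for $i>\dim\mathfrak s'$, and we use descending induction on $i\ge1$. If $\pi$ is irreducible, choose an exact sequence $0\to\pi_1\to J\to\pi\to0$. Then $\operatorname{Ext}^i(C,\pi)$ embeds in $\operatorname{Ext}^{i+1}(C,\pi_1)=0$. The general case follows by induction on length.

The long exact sequence of (6) now shows that
$$\operatorname{Ext}^i_{\mathfrak g',K'}(\Pi,\pi)\longrightarrow\bigoplus_{b\le n}\operatorname{Ext}^{b+i}_{\mathfrak g',K'}(E^b(\Pi),\pi)$$
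is bijective for $i\ge1$ and surjective for $i=0$. Terms with $b>n$ vanish because $\dim\mathfrak s'\le n$. This is the map in Theorem A(1). ∎

## 6. The Euler characteristic

For arbitrary Harish-Chandra modules define
$$\chi(\Pi,\pi)=\sum_i(-1)^i\dim\operatorname{Ext}^i_{\mathfrak g',K'}(\Pi,\pi).$$
We show that this is finite, that it agrees with (1), and that it satisfies Theorem A(3).

**Formula (1) for any good filtration.** Give $\Pi$ a $K$-stable good filtration. Let $Z\subset K'$ be the connected normal subgroup with Lie algebra $\mathfrak{so}(c)$. Only finitely many $Z$-types occur in $\pi$. Let $\Pi'$ be the sum of the corresponding isotypic components of $\Pi$. It is a $(\mathfrak g',K')$-direct summand, and it has the same Ext groups into $\pi$ as $\Pi$ has.

The module $\operatorname{gr}\Pi'$ is finitely generated over $S(\mathfrak s)^Z$. That ring is finite over $S(\mathfrak s')[\Omega]$, and $\Omega$ acts nilpotently. So $\operatorname{gr}\Pi'$ is finitely generated over $S(\mathfrak s')$.

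Take a finite graded $K'$-equivariant free resolution of $\operatorname{gr}\Pi'$, with terms $S(\mathfrak s')\otimes T_i$ and $\dim T_i<\infty$. Lifting generators successively gives a resolution of $\Pi'$ by the projective modules $U(\mathfrak g')\otimes_{U(\mathfrak k')}T_i$. Hence
$$\chi(\Pi,\pi)=\sum_i(-1)^i\dim\operatorname{Hom}_{K'}(T_i,\pi).\tag{9}$$
By the Koszul complex, the part of degree $t$ of the virtual $K'$-module $\sum(-1)^iT_i$ is $\sum(-1)^i\wedge^i\mathfrak s'\otimes\operatorname{gr}_{t-i}\Pi'$. Summing over degrees gives (1), with the given filtration in place of $\Pi_{\le t}$.

**The filtration $\Pi_{\le t}$ is good.** Goodness passes to submodules, so by (F1) it suffices to treat $I=I(V,\lambda)$. The following calculation is a form of the spectrum generating identity of Branson, Ólafsson and Ørsted.

Normalize the invariant form on $\mathfrak s$ by $\langle h,h\rangle=1$. For $x=\operatorname{Ad}(k)h$ and $\xi\in\mathfrak s$, we have $\xi\equiv\langle\xi,x\rangle x+[\xi,x]$ modulo $\operatorname{Ad}(k)\mathfrak n$. So for $f\in I$,
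$$(\xi f)(k)=\lambda\langle\xi,x\rangle f(k)+([\xi,x]f)(k).$$
Let $\xi_+$ be a highest weight vector of $\mathfrak s$, and let $f$ be a $\mathfrak k$-highest weight vector of weight $\mu$. Expand $x$ in weight vectors. Only its lowest weight component contributes to $[\xi_+,x]f$, and we obtain
$$\xi_+f=(\lambda+\mu_1)\langle\xi_+,x\rangle f.\tag{10}$$

By the interlacing rule for $\mathfrak{so}(n+1)\downarrow\mathfrak{so}(n)$, the entries $\mu_2,\mu_3,\dots$ of the types in $I$ are bounded. For large $\mu_1$, the multiplicity of $\mu$ is unchanged when $\mu_1$ increases by one. Multiplication by $\langle\xi_+,x\rangle$ is injective, so it is then a bijection between the corresponding spaces of highest weight vectors. By (10), the same is true of $\xi_+$.

Since $\mathfrak s$ raises $\mu_1$ by at most one, the filtration is good. This proves (1).

**Proof of Theorem A(3).** Let $S(\mathfrak s)$ act on the space $I$ by multiplication by the functions $\langle\xi,x\rangle$. The preceding argument shows that $I_{\le t}$ is also good for this commutative action.

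Lift a graded free resolution for this action, as above. The resulting virtual module $\sum(-1)^iT_i$ is the Euler characteristic of $\operatorname{Tor}_*^{S(\mathfrak s')}(\mathbb C,I')$, where $I'$ is the sum of the relevant $Z$-isotypic components. This virtual module depends only on the graded $K'$-character, so it equals the one in (9).

Under multiplication, $I$ is the module of sections of an algebraic vector bundle on the affine quadric
$$K_{\mathbb C}/M_{\mathbb C}=\{\langle x,x\rangle=1\}.$$
The linear functions in $\mathfrak s'$ cut out the complexification of $\Sigma$ transversally. Thus $\operatorname{Tor}_*^{S(\mathfrak s')}(\mathbb C,I)$ is $\mathcal V(\Sigma)$, concentrated in degree zero. Substituting in (9) proves A(3). ∎

## 7. Multiplicities and automatic continuity

Theorem A(1) and Section 6 prove the formula of A(2) for $\operatorname{Hom}_{\mathfrak g',K'}(\Pi,\pi)$. When $\pi=J=J(W,\nu)$, the sum over $a$ telescopes by (3). For every Harish-Chandra module $\Pi$ we get
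$$\dim\operatorname{Hom}_{\mathfrak g',K'}(\Pi,J)=\chi(\Pi,J)+\sum_b[H_b(\mathfrak u,E^b(\Pi)):W_\nu].\tag{11}$$

Let $I=I(V,\lambda)$. Formula (3) for $G$ gives $E^p(I)\cong E^{p+1}(I)\cong\Phi$, and all other $E^b(I)$ vanish. By A(3) and Frobenius reciprocity, $\chi(I,J)$ equals
$$g:=[\mathcal V(\Sigma):W].$$
This proves Theorem B for maps of Harish-Chandra modules.

A continuous operator is determined by its restriction to $K$-finite vectors. To finish Theorems A and B, it remains to prove automatic continuity. By (F1) it suffices to treat maps $I\to J(W,\nu_0)$.

Put $\mathcal Y=(I/\mathfrak uI)_W$. Linear forms on $\mathcal Y$ correspond to $M'$-maps $I/\mathfrak uI\to W$. Call such a form *continuous* if the corresponding map extends continuously to $I^\infty$. By Frobenius reciprocity, we must show that every $\varphi\in\operatorname{Hom}_{\mathbb C[h]}(\mathcal Y,\mathbb C_{\nu_0})$ is continuous.

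By Lemma 3 and (11) for generic $\nu$, we can write
$$\mathcal Y=\mathbb C[h]^g\oplus T,$$
where $T$ is torsion. Let $e_{j,\nu}$ be the form that vanishes on $T$ and evaluates the $j$-th coordinate at $h=\nu$.

**The free part.** We use the usual kernels, as in [KS2, F]. Let $o=eP$, and identify $S^n\setminus\{o\}$ with $N=\mathbb R^d\times\mathbb R^c$, with coordinates $(z,y)$. Then $N'$ translates $z$, and $\Sigma=\{z=0,\ |y|=1\}$.

Choose a basis $u_1,\dots,u_g$ of the $M'$-invariant sections of $\operatorname{Hom}(\mathcal V,W)$ over $\Sigma$. The kernels
$$|y|^{\lambda+\nu-n}\,u_j(y/|y|)$$
are meromorphic families of distributions in $\nu$. They define $P'$-maps from sections compactly supported in this chart to $W_\nu$.

In the opposite chart, centred at $o$, these kernels are homogeneous of degree $\lambda-\nu-n$ on $\mathbb R^n\setminus\{0\}$. For $\nu-\lambda\notin\mathbb Z$ they have unique homogeneous extensions [H, Theorem 3.2.3]. Polar coordinates show that these extensions $A_{j,\nu}$ are meromorphic in $\nu\in\mathbb C$.

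By uniqueness, $A_{j,\nu}$ is $L'$-equivariant. For $\xi\in\mathfrak u$, the distribution $A_{j,\nu}\circ\xi$ is supported at $o$ and has $h$-eigenvalue $\nu-1$. Distributions supported at $o$ have eigenvalues in $\lambda+\mathbb N$. Hence $A_{j,\nu}\circ\xi=0$ for generic $\nu$.

For generic $\nu$, the $A_{j,\nu}$ are thus $g$ independent continuous elements of $\operatorname{Hom}_{\mathbb C[h]}(\mathcal Y,\mathbb C_\nu)$. Their matrix in the basis $e_{j,\nu}$ is meromorphic and generically invertible. Inverting it exhibits each $e_{j,\nu}$ as a meromorphic family of distributions. This family is holomorphic on the dense subspace of $K$-finite vectors, so it has no poles.

The Taylor coefficients of the $e_{j,\nu}$ at $\nu_0$ are therefore continuous. They span all generalized $\nu_0$-eigenforms on $\mathcal Y$ that vanish on $T$.

**The torsion part.** Since $Y_W$ is free, $T$ lies in the kernel of $\mathcal Y\to Y_W$, which is contained in $(\Gamma(I/\mathfrak uI))_W$. By the Artin–Rees lemma, for large $k$ it embeds in the finite-dimensional $\mathbb C[h]$-module
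$$\big(I/(\mathfrak uI+\mathfrak n^kI)\big)_W.$$
Extend $\varphi|_T$ to a generalized $\nu_0$-eigenform $\psi$ on this module. It is continuous by (F1). The difference $\varphi-\psi$ is a generalized $\nu_0$-eigenform vanishing on $T$, so it is continuous too. This completes the proofs of Theorems A and B. ∎

## 8. Proof of Theorem C

Let $\widehat X=\operatorname{Hom}_{\mathfrak p}(U(\mathfrak g),V_\lambda)$ be the space of formal Taylor series of sections at $o$. Let $X$ be its subspace of polynomials. As an $L$-module, $X\cong S(\mathfrak n)\otimes V_\lambda$. By the duality theorem [KP, Part I, Theorem 2.9], the space of differential symmetry breaking operators is
$$\operatorname{Hom}_{L'}(X/\mathfrak uX,W_\nu).$$
The same space describes the holomorphic differential operators for $D_d\subset D_n$, since the complexified data coincide. In that setting every continuous symmetry breaking operator is differential [KP, Part I, Theorem 5.3].

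The module $X$ is the graded dual of a generalized Verma module. It has finite length, and each simple constituent is generated over $S$ by its lowest $h$-eigenspace. So $X$ is finitely generated over $S$.

The standard complex for $\operatorname{Ext}^*_{\mathfrak g,M}(F,X)$ is the direct sum of its $h$-weight subcomplexes. The complex for $\widehat X$ is their product. Since $h$ centralizes $M$, Cartan's homotopy formula shows that every subcomplex of nonzero weight is acyclic. So the two complexes have the same cohomology, and Shapiro's lemma gives
$$\operatorname{Ext}^b_{\mathfrak g,M}(F,X)=\operatorname{Ext}^b_{\mathfrak p,M}(F,V_\lambda)=\operatorname{Ext}^b_{\mathfrak g,K}(F,I(V,\lambda)).$$

Thus Case II applies, with $E^b(X)\cong\Phi$ for $b=p,p+1$ and $E^b(X)=0$ otherwise. By (8),
$$H_j(\mathfrak u,X)\cong H_{j+p}(\mathfrak u,\Phi)\oplus H_{j+p+1}(\mathfrak u,\Phi)\qquad(j\ge1).$$
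The terms of the Koszul complex are semisimple $L'$-modules with finite-dimensional $h$-eigenspaces. Its Euler characteristic is
$$\sum_j(-1)^j\wedge^j\mathfrak u\otimes S(\mathfrak n)\otimes V_\lambda=S(\mathfrak n/\mathfrak u)\otimes V_\lambda.$$
The contributions of the higher homology telescope, leaving
$$X/\mathfrak uX\cong\big(S(\mathfrak n/\mathfrak u)\otimes V_\lambda\big)\oplus H_{p+1}(\mathfrak u,\Phi)$$
as $L'$-modules. This proves Theorem C. ∎

## 9. Three consequences

### 9.1 The Kobayashi–Speh conjecture

Let $(G,G')=(O(n+1,1),O(n,1))$ with $n\ge3$, and let $\operatorname{sgn}$ be the time-orientation character. We recall the classical structure theory [BW, Co, KS2].

For irreducible finite-dimensional $F$, the modules $I_p=\operatorname{Ind}_P^GH_p(\mathfrak n,F)$ form the BGG complex. Put $U_0=F$, and let $U_p$ be the image of $I_{p-1}\to I_p$. For $p<n$ there are exact sequences
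$$0\to U_p\to I_p\to U_{p+1}\to0.$$
For $p\le(n+1)/2$, the module $U_p$ is irreducible. The graded module $E^\bullet(U_p)$ is the sum of $F$ in degree $p$ and $F\otimes\wedge^{n+1}\mathfrak s$ in degree $n+1-p$, where $\wedge^{n+1}\mathfrak s$ is viewed as a character of the component group.

The *standard sequence* of $F$ is $\Pi_p(F)=U_p\otimes\operatorname{sgn}^p$, for $0\le p\le(n+1)/2$. Define $U'_q$ and $\pi_q(F')$ in the same way for $G'$, for $0\le q\le n/2$. The following was conjectured in [KS2]; see also [KS3].

**Corollary 4.** If $F'$ occurs in $F|_{G'}$, then $\operatorname{Hom}_{G'}(\Pi_p(F)^\infty,\pi_q(F')^\infty)$ has dimension one for $q\in\{p,p-1\}$, and is zero otherwise.

*Proof.* For $q=p$, apply the surjectivity in A(1) with $b=p$. For $q=p-1$, apply it with $b=n+1-p$, using $\wedge^{n+1}\mathfrak s=\wedge^n\mathfrak s'\otimes\operatorname{sgn}$. In both cases we get a nonzero operator, which is continuous by A(2). It is unique up to a scalar by the multiplicity one theorem [SZ].

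Now let $q\notin\{p,p-1\}$, and restrict to the identity components. The module $U'_q$ embeds in a sum of principal series $J=J(W,\nu)$ with $W_\nu\subset H_q(\mathfrak u,F')$. Apply (11) to $U_p$ and such a $J$. The sum over $b$ vanishes by Kostant's theorem, since $q\ne p$ and $q<n+1-p$. By (3), $\chi(F,J)=0$. Additivity and A(3) then give
$$\chi(U_p,J)=2\sum_{j<p}(-1)^{p-1-j}[H_j(\mathfrak n,F):W].$$

Let $(f_0,f_1,\dots)$ be a highest weight of $F$. For $j<n/2$, the corresponding $\mathfrak m$-type in $H_j(\mathfrak n,F)$ has highest weight
$$(f_0+1,\dots,f_{j-1}+1,f_{j+1},\dots),$$
up to the sign of the last entry. The highest weight of $W$ is obtained from that of $F'$ in the same way, with $j$ replaced by $q^*=\min(q,n-1-q)$.

The weights of $F$ and $F'$ interlace. It follows that $[H_j(\mathfrak n,F):W]$ vanishes unless $j\in\{q^*,q^*+1\}$, and that these two terms cancel when both occur in the sum. Hence $\chi(U_p,J)=0$ unless $q^*=p-1$. That equality would force $q=p-1$ or $q=p=n/2$. ∎

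### 9.2 The de Sitter and Lorentz groups

**Corollary 5.** Let $(G,G')=(SO_0(4,1),SO_0(3,1))$, $\dim V=2\ell+1$ and $W=\mathbb C_m$, with $|m|\le\ell$. Nonzero differential symmetry breaking operators exist exactly when $\nu-\lambda\in\mathbb N$. They form a space of dimension two if
$$\lambda,\nu\in\mathbb Z,\qquad |m|\le1-\lambda\le\nu-2\le\ell-1,$$
and of dimension one otherwise.

*Proof.* The first term in Theorem C equals one when $\nu-\lambda\in\mathbb N$. Since $d=2$, only $p=0,1$ can contribute to $m_{p+1}$.

For $p=1$, $\Phi$ has highest weight $(\ell-1,1-\lambda)$. Its constituents $(j,i)$ under $G'$ satisfy $\ell-1\ge j\ge1-\lambda\ge|i|$. Their second homology gives each pair $(\nu,m)=(j+2,i)$ in this range once.

For $p=0$, $\Phi$ has highest weight $(-\lambda,\ell)$, and $-\lambda\ge j\ge\ell\ge|i|$. The first homology has $|m|=j+1>\ell$, so it does not contribute. ∎

This gives the dimensions in the range $|m|<\ell$ left open in [PV]. The case $p=0$ also recovers the sporadic range found there: $\lambda,\nu\in\mathbb Z$, $\ell<|m|\le1-\lambda$ and $|\nu-1|\le\ell$.

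### 9.3 Clerc's example

**Corollary 6.** Let $n\ge4$. Consider the $SO(n-2)$-invariant symmetry breaking operators from holomorphic functions of weight $\lambda\in\mathbb C$ on $D_n$ to holomorphic functions of weights $(\nu_1,\nu_2)$ on the bidisc. Their space has dimension at most one. It is nonzero exactly in the following cases:

- $\nu_1=\nu_2\in\lambda+2\mathbb N$;
- $\{\nu_1,\nu_2\}=\{-j,\,j+2\}$, where $j\in\mathbb N$ and $-\lambda-j\in2\mathbb N$.

*Proof.* Apply Theorem C with $d=2$ and $V$ trivial. The invariants in $S(\mathbb C^{n-2})$ give the first family.

A contribution from $m_{p+1}$ requires $p=0$ and $\lambda=-k$ with $k\in\mathbb N$. Then $\Phi$ is the space of harmonic polynomials of degree $k$ on $\mathbb C^{n+2}$. Its $SO(n-2)$-invariants form the $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$-module
$$\bigoplus_{j\ge0,\ k-j\in2\mathbb N}S^j\mathbb C^2\boxtimes S^j\mathbb C^2.$$
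The first homology of the $j$-th summand has weights $(-j,j+2)$ and $(j+2,-j)$. ∎

The operators of [C, Section 6] belong to the first family.
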